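# The many-body Fu–Kane–Mele index is a complete invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bachmann, Bols and Rahnama defined a $\mathbb Z_2$ index for stably short-range entangled states of two-dimensional lattice fermions with charge conservation and time reversal symmetry. Their theorem shows that there are at least two phases. We prove that there are exactly two: states with the same index are stably related by a symmetry-preserving locally generated automorphism. The states may be strongly interacting and need not be translation invariant. We also prove that all disordered class AII states are stably short-range entangled, as those authors expected.

## 1. Results

### Setting

We use the setting of [1]. Let $\mathcal A$ be the CAR algebra over $\ell^2(\mathbb Z^2;\mathbb C^n)$, with local subalgebras $\mathcal A_X$. It carries the charge rotations $\rho_\phi$ and the parity $\theta=\rho_\pi$. Time reversal $\tau$ is an on-site antilinear automorphism that preserves the charge of each site and satisfies $\tau^2=\theta$. Thus $\tau\rho_\phi=\rho_{-\phi}\tau$. A state is *symmetric* if $\omega\circ\rho_\phi=\omega$ and $\omega\circ\tau=\bar\omega$.

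Tensor products are graded, and stacks that differ in the order of their layers are identified. A *product state* is a product of pure even single-site states. *Adding ancillas* means stacking with a symmetric product state, with the same finite number of modes at every site. Our ancillas are Kramers pairs of modes, each pair initially filled or empty.

Let $\mathcal F$ be the set of non-increasing positive functions that decay faster than every power. An *interaction* is a uniformly bounded family of even self-adjoint elements $K_z(t)$, continuous in $t\in[0,1]$, such that $\operatorname{dist}(K_z(t),\mathcal A_{B(z,s)})\le f(s)$ for some $f\in\mathcal F$. It generates a flow by
$$\partial_t\alpha_t(A)=\alpha_t\Big(i\sum_z[K_z(t),A]\Big),\qquad \alpha_0=\mathrm{id}.$$
The map $\alpha^K=\alpha_1$ is a *locally generated automorphism* (LGA). A symmetry $g$ acts on interactions by $i(gK)_z=g(iK_z)$. An LGA is *symmetry preserving* if its interaction is fixed by $\tau$ and all $\rho_\phi$.

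(In [1], tails are measured relative to $\|K_z\|$. To meet that convention, add a large multiple of the telescoping terms $S_z-S_{z+(1,0)}$, where $S_z$ is an ancilla spin component. This does not change the flow.)

A state is *short-range entangled* (SRE) if an LGA maps it to a product state. Let $\mathcal P$ be the class of symmetric states that are SRE after adding ancillas. Write $\omega\sim\omega'$ if, after adding ancillas, the two states are related by a symmetry-preserving LGA. The equivalence classes are the *phases*. A state is *trivial* if it is equivalent to a symmetric product state.

An *AII state* is the quasi-free state $\omega_P$ of a time-reversal invariant projection $P$ with exponentially decaying matrix elements.

### Previous results

**Theorem (Bachmann–Bols–Rahnama [1]).** *There is a map $\operatorname{Ind}:\mathcal P\to\{\pm1\}$ that is constant on phases, multiplicative under stacking, and equal to $+1$ on product states. If an AII state $\omega_P$ lies in $\mathcal P$, then $\operatorname{Ind}(\omega_P)=(-1)^{\mathrm{FKM}(P)}$. Translation-invariant AII states lie in $\mathcal P$.*

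In particular, the Kane–Mele state $\omega_{\rm KM}\in\mathcal P$ has index $-1$.

Mazhar and Shapiro [2] express this index through an index of a pair of pure states, and prove a completeness theorem for the one-dimensional Majorana number. The completeness theorems I know for interacting two-dimensional states need extra structure. The paper [3] treats spin states prepared by a symmetric entangler. The paper [4] treats states without symmetry that satisfy exact entropy identities. Invertible field theory predicts exactly two phases in our setting [5]. To my knowledge this had not been proved for lattice states.

### New results

**Theorem A.** *For all $\omega,\omega'\in\mathcal P$,*
$$\omega\sim\omega'\quad\Longleftrightarrow\quad \operatorname{Ind}(\omega)=\operatorname{Ind}(\omega').$$
*Thus $\operatorname{Ind}$ is an isomorphism from $\mathcal P/\!\sim$ onto $\mathbb Z_2$. Every state in $\mathcal P$ is equivalent either to the vacuum or to the free-fermion state $\omega_{\rm KM}$.*

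**Theorem B.** *Every AII state lies in $\mathcal P$. Hence $\operatorname{Ind}(\omega_P)=(-1)^{\mathrm{FKM}(P)}$ for every AII state.*

### Method

We cut the state into large triangles, using a disentangler that breaks the symmetry. We restore the symmetry by letting ancilla spins control which symmetry image of the disentangler is used. This is done first for $U(1)$ (Section 6) and then for $\tau$ (Section 7). Each step is approximate, and a Newton iteration (Section 3) makes it exact.

Several ideas come from elsewhere:

- Fluctuating symmetry-breaking patterns come from decorated domain walls [6] and Kitaev's homotopy picture (see [7]).
- Disentangling by opening holes is used in [4].
- The parity of a wire in Section 4 is the usual Majorana index [2, 8].
- The Majorana dimers of Section 6 are modelled on [9].
- The final obstruction is the half-integer domain-wall charge of Qi, Hughes and Zhang [10].

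## 2. Standard tools

Write $\psi_X$ for the restriction of $\psi$ to $\mathcal A_X$, and put $\psi^U=\psi(U^*\,\cdot\,U)$.

We use a large integer $L$. A quantity is *negligible* if it is $O(L^{-p})$ for every $p$, uniformly in position, in the labels introduced below, and in the number of ancilla modes. We write $\approx$ for equality up to a negligible norm error. A *circuit at scale $L$* consists of $O(1)$ layers of disjointly supported even unitaries of diameter $O(L)$.

**(T1) Locality.** Let $A\in\mathcal A_X$ be even, with $X$ finite. Then $(\alpha^K)^{\pm1}(A)$ is within $|X|\,\|A\|\,g(s)$ of an even element supported in the $s$-neighbourhood of $X$. Here $g\in\mathcal F$ depends only on the norm and decay bounds of $K$. This follows from the fermionic Lieb–Robinson bound [11].

**(T2) Comparison.** For any set $X$ and any $A\in\mathcal A_X$, Duhamel's formula and (T1) give
$$\|\alpha^K(A)-\alpha^{K'}(A)\|\le\|A\|\sum_z\min\Big\{2\sup_t\|K_z(t)-K_z'(t)\|,\ g(\operatorname{dist}(z,X))\Big\},$$
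where $g\in\mathcal F$ depends only on the bounds of $K$ and $K'$.

**(T3) Product states.** Let $\omega_*$ be a product state with single-site support projections $p_z$. For every even state $\chi$ and every set $O$, the gentle measurement lemma [12] gives
$$\|\chi-\chi_{O^c}\otimes(\omega_*)_O\|\le4\Big(\sum_{z\in O}\chi(1-p_z)\Big)^{1/2}.$$

**(T4) Uhlmann's theorem.** Let $M$ be finite and nonempty. Let $\psi,\chi$ be even states with $\|\psi_{M^c}-\chi_{M^c}\|\le\epsilon<2$. Then their GNS representations are not disjoint.

If both states are pure, they are therefore given by homogeneous vectors $\Psi,\Xi$ in one irreducible representation. There is then a homogeneous unitary $W\in\mathcal A_M$ with $\|W\Psi-\Xi\|^2\le\epsilon$. It can be taken even if the two vectors have the same parity, and $U(1)$-invariant if they have the same definite charge.

To see this, write $\mathcal A$ as the ordinary tensor product of $\mathcal A_M$ and its commutant. The commutant has the same even part as $\mathcal A_{M^c}$, so the two states are $\epsilon$-close on it. This excludes disjointness. Uhlmann's theorem [12] gives $W$ from the polar decomposition of the matrix representing $A\mapsto\langle\Xi,A\Psi\rangle$ on $\mathcal A_M$. That matrix is homogeneous, even or $U(1)$-invariant in the respective cases.

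## 3. From approximate to exact disentangling

Let $G$ be either $U(1)$ or the full group generated by $U(1)$ and $\tau$.

**Proposition 1.** *Let $\omega$ be a symmetric SRE state. Suppose that, for an unbounded set of $L$, one can add ancillas and find*

- *a circuit $V$ at scale $L$ with $G$-invariant gates, and*
- *a $G$-invariant product state $\omega_0$ with site projections $p_z$,*

*such that $\sup_z\omega^V(1-p_z)\approx0$. Then, after adding ancillas, the LGA of a $G$-invariant interaction maps $\omega$ exactly to a $G$-invariant product state.*

*Proof.* **One Newton step.** Suppose conjugation by $V^{\pm1}$ enlarges supports by at most $R$. Put
$$\psi=\omega^V,\qquad q_z=1-p_z,\qquad B_z=B(z,4R),\qquad \|A\|_\psi=\psi(A^*A)^{1/2}.$$
Write $\psi=\omega_*\circ\beta$, where $\omega_*$ is a product state and $\beta$ is a fixed LGA composed with $\operatorname{Ad}V^*$.

By (T1), approximate $\beta(q_z)$ by an even $X\in\mathcal A_{B(z,2R)}$. Let $P_*$ be the support projection of $\omega_*$ on this ball. Then $\|XP_*\|=\|X\|_{\omega_*}$ and $\|X-XP_*\|_{\omega_*}=0$. Approximating $\beta^{-1}(XP_*)$ gives $A_z\in\mathcal A_{B_z}$ with
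$$\|A_z\|\le\|q_z\|_\psi+\delta(R),\qquad \|q_z-A_z\|_\psi\le\delta(R).$$
Here $\delta\in\mathcal F$ depends only on the original state. Put
$$\epsilon=\sup_z\|q_z\|_\psi+\delta(R)^{1/2},$$
and assume $\epsilon\le1$.

Write $X\doteq Y$ if $\|X-Y\|_\psi\le CR^c\epsilon^2$ with absolute constants $C,c$. This relation is preserved by left multiplication by contractions. Also $Xq_y\doteq0$ whenever $\|X\|\le\epsilon$.

We may therefore multiply $A_z$ on the right by $P_z=\prod_{y\in B_z}p_y$. We may also average it over $G$, since $q_z$, $P_z$ and $\|\cdot\|_\psi$ are invariant. Now $A_z$ is $G$-invariant, $\|A_z\|\le\epsilon$, and $q_z\doteq A_z=A_zP_z$. For $y\notin B_z$ it follows that
$$q_yq_z\doteq q_yA_z=A_zq_y\doteq0.\tag{1}$$

Order the sites lexicographically and define
$$e_x=q_x\prod_{y\in B_x,\,y<x}p_y,\qquad D_x=e_xA_x\doteq e_x,\qquad k_x=D_x^*-D_x.$$
If $x\notin B_z$, then $[q_z,k_x]=0$. If $x\in B_z$, then $D_xq_z=0$, and so
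$$[q_z,k_x]=-D_x^*q_z-q_zD_x\doteq-q_ze_x\doteq-q_zq_x\prod_{y\in B_z,\,y<x}p_y.$$
The last step uses (1) to insert or delete factors $p_y$ with $y\notin B_x$ or $y\notin B_z$. Summing over $x\in B_z$ gives
$$\sum_x[q_z,k_x]\doteq-q_z(1-P_z)=-q_z.\tag{2}$$

Tile the plane by boxes $b$ of side $20R$. Apply the $G$-invariant gates $\exp\sum_{x\in b}k_x$ in four layers, and call this circuit $U$. Taylor expansion gives
$$\Big\|U^*q_zU-q_z-\sum_x[q_z,k_x]\Big\|\le CR^c\epsilon^2.$$
By (2), $\|q_z\|_{\psi^U}\le CR^c\epsilon^2$. The circuit $UV$ enlarges supports by at most $\lambda R$, for an absolute constant $\lambda\ge2$.

**Iteration.** Take $R_0$ proportional to $L$ and $R_j=\lambda^jR_0$. Repeating the step gives numbers $u_j=R_j^c\epsilon_j$ with
$$u_{j+1}\le C\lambda^cu_j^2+O(R_j^{-\infty}).$$
By hypothesis $u_0$ is negligible. Fix $L$ large. Induction gives $C\lambda^cu_j\le\frac12$ for all $j$, and hence $u_j\to0$. Then $u_{j+1}\le o(1)u_j+O(R_j^{-\infty})$, which implies $\epsilon_j=O(R_j^{-\infty})$.

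Run the $j$-th circuit during the time interval $[1-2^{-j},1-2^{-j-1}]$, switching each layer on and off continuously. Its generators have range $4R_j$ and norm $O(2^j\epsilon_j)=O(R_j^{-\infty})$. Together they form a $G$-invariant interaction. Its LGA maps $\omega^V$ to a state that vanishes on every $q_z$, which is $\omega_0$.

**The initial circuit.** At each site add two Kramers pairs. Let $|1\rangle$ and $|2\rangle$ be the vectors in which only the first pair, or only the second pair, is filled. Both are time-reversal invariant and have charge two. Start in $|1\rangle$.

For a $G$-invariant gate $U$, use one such ancilla in its support and put
$$U'=U\otimes|1\rangle\langle1|+1\otimes(1-|1\rangle\langle1|),\qquad y=\tfrac\pi2\big(|2\rangle\langle1|-|1\rangle\langle2|\big).$$
Then $\exp(-U'yU'^*)\exp(y)$ applies $U$ and returns the ancilla to $|1\rangle$. Both exponents are $G$-invariant and have norm $\pi/2$. So the action of $V$ on our state is also produced by a $G$-invariant interaction. ∎

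## 4. Cutting an SRE state into triangles

### Geometry and definitions

Choose the Euclidean metric in which $\mathbb Z^2$ is an equilateral triangular lattice. Triangulate the plane with vertex set $L\mathbb Z^2+a$, where $a$ is generic, so that no site lies on a dividing line. Denote vertices by $u,v,w$, edges by $e$ and triangles by $\Delta$. Let $F_v$ be the Voronoi hexagon of $v$.

Put $r=L/200$. For an edge $e$ with midpoint $m_e$, let
$$M=B(m_e,r),\qquad M^+=B(m_e,20r).$$
The line containing $e$ divides the plane into half-planes $N$ and $S$.

Fix a symmetric SRE state $\omega$. A *disentangler* is an interaction $K$ for which $\omega\circ\alpha^K$ is a product state. If $K$ is a disentangler, so are $\rho_\phi K$ and $\tau K$. All disentanglers below obey common bounds independent of $L$.

Suppose the plane is partitioned into pieces, with a disentangler assigned to each piece. The *patchwork* interaction is defined as follows. If $z$ lies in a piece $F$ with disentangler $K$, its term is $\mathbb E_F(K_z)$, where $\mathbb E_F$ is the trace-preserving conditional expectation onto $\mathcal A_F$. Let $\beta$ be the resulting LGA. Then (T2) gives:

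**(P)** At a site at distance $d$ from the boundary of its piece, $\omega\circ\beta$ is $O(d^{-\infty})$-close to the product state $\omega\circ\alpha^K$ of that piece.

On a hexagon $F_v$, the patchwork acts through its time-one propagator. We call this even unitary the *face gate* $U_v(K)\in\mathcal A_{F_v}$. It satisfies $U_v(gK)=g(U_v(K))$ for every symmetry $g$.

Now fix an edge $e=(v,w)$ and disentanglers $K,K'$. Let $\mu$ be the restriction of $\omega^{U_v(K)U_w(K')}$ to $M^+$. A *cut* is an even unitary $E\in\mathcal A_M$ such that
$$\mu^E\approx(\mu^E)_N\otimes(\mu^E)_S.$$

To construct cuts we use an auxiliary pure state $\psi$, the *wire*. It is obtained from $\omega$ by the patchwork of $K$ and $K'$ on the two half-planes bounded by the perpendicular bisector of $e$. By (T2), $\psi_{M^+}\approx\mu$.

### Factorisation

**Lemma 2.**

*(a) If $E$ is a cut, then $\psi^E\approx(\psi^E)_N\otimes(\psi^E)_S$ on all of $\mathcal A$.*

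*(b) Assign a disentangler to every vertex and a corresponding cut to every edge. Apply all face gates to $\omega$, and then all cuts. The restriction of the result to each triangle is negligibly close to a pure state.*

*Proof.* Let $\chi$ be the state in question. Put $Y=N$ in (a) and $Y=\Delta$ in (b), and let $\chi'=\chi_Y\otimes\chi_{Y^c}$.

Write $\chi=\omega_*\circ\beta$, where $\omega_*$ is a product state with site projections $p_z$. Here $\beta$ is an LGA with uniform bounds, composed with conjugation by the cuts. Put $h_z=\beta^{-1}(1-p_z)$. Then $\chi(h_z)=0$, and (T3) gives
$$\|\chi'-\chi\|^2\le16\sum_z\chi'(h_z).$$
For $s\ge4r$, the projection $h_z$ is within $O(s^{-\infty})$ of $\mathcal A_{B(z,s)}$. Choose
$$s_z=\max\{4r,|z-m_e|/4\}\ \text{ in (a)},\qquad s_z=\max\{4r,\operatorname{dist}(z,\partial\Delta)/2\}\ \text{ in (b)}.$$
Each ball $B(z,s_z)$ satisfies one of the following.

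1. It does not meet $\partial Y$. Then $\chi'=\chi$ on it.
2. It lies in the disc $M^+$ of $e$, or of a side of $\Delta$, and $s_z=4r$. Then $\chi'\approx\chi$ on it by the definition of a cut. There are $O(L^2)$ such balls.
3. It avoids the discs $M$ and has distance at least $s_z$ from the patchwork boundaries. Then, by (P) and (T3), both $\chi$ and $\chi'$ are $O(s_z^{-\infty})$-close on it to the same product state.

Summing over $z$ gives $\chi'\approx\chi$. In (b), the eigenvalues $\lambda_j$ of the density matrix on $\Delta$ therefore satisfy $\sum_j\lambda_j^3\approx1$, by the Schmidt decomposition. So the largest is $\approx1$. ∎

**Lemma 3.** *On $\mathcal A_{M^c}$ we have $\psi\approx\psi_N\otimes\psi_S$.*

*Proof.* Let $\Gamma$ consist of the sites outside $M$ whose direction from $m_e$ is within $45^\circ$ of the bisector. Let $O=M^c\setminus\Gamma$. By (P) and (T3), $\psi_{M^c}$ is negligibly close to $\psi_\Gamma$ tensored with a product state on $O$.

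Write $\psi=\omega_*\circ\alpha^H$, with $\omega_*$ a product state and $H$ an interaction with uniform bounds. Let $H'_z=\mathbb E_N(H_z)$ for $z\in N$ and $H'_z=\mathbb E_S(H_z)$ for $z\in S$. The state $\omega_*\circ\alpha^{H'}$ factorises exactly between $N$ and $S$.

Every site $z$ has distance at least $c(r+|z-m_e|)$ from $\partial N$ or from $\Gamma$, for an absolute $c>0$. So (T2) gives $\psi\approx\omega_*\circ\alpha^{H'}$ on $\mathcal A_\Gamma$. Thus $\psi_{M^c}$ is close to a factorised state, and hence to the product of its own marginals. ∎

### Even wires

Let $(\mathcal H,\Psi)$ be the GNS space and vector of $\psi$, and let $\Theta$ implement parity. Let $\theta_N$ be parity restricted to $N$. By Lemma 3, $\psi\circ\theta_N\approx\psi$ outside $M$. By (T4), $\theta_N$ is therefore implemented on $\mathcal H$ by a unitary $\Theta_N$, which we normalise so that $\Theta_N^2=1$.

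By irreducibility, $\Theta_N$ commutes or anticommutes with $\Theta$. Call the wire *even* if they commute. If they anticommute, $\Theta_N$ maps even vectors to odd vectors. Hence the wire is even whenever
$$\|\psi^W\circ\theta_N-\psi^{W'}\|<2\quad\text{for some even unitaries }W,W'\in\mathcal A.\tag{3}$$

**Lemma 4.** *A wire is even in each of these cases:*

*(a) it has a cut;*

*(b) $K=K'$;*

*(c) it is the stack of two copies of a wire;*

*(d) $K$ and $K'$ are $U(1)$-invariant.*

*Proof.* (a) Lemma 2(a) gives (3) with $W=W'=E$.

(b) In the patchwork, restore the original terms $K_z$ for $|z-m_e|\le30r$. This is a bounded even perturbation of the generator, so the new state is $\psi^W$ for an even unitary $W\in\mathcal A$. By (T2), this state is negligibly close to a product state on $M^+$, and it still satisfies (P). The proof of Lemma 2(a) applies to it with $E=1$. This gives (3) with $W'=W$.

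(c) For one copy, (T4) gives a homogeneous $W$ with $\psi\circ\theta_N\approx\psi^W$. For two copies, the even unitary $W\otimes W$ has the same property.

(d) The charge rotations are implemented on $\mathcal H$. They conjugate $\Theta_N$ into $\lambda(\phi)\Theta_N$, where $\lambda$ is continuous, $\lambda^2=1$ and $\lambda(0)=1$. So $\lambda(\pi)=1$. ∎

**Lemma 5.** *After adding a number of ancilla modes that depends only on $n$ and $L$, every even wire has a cut. If $K$ and $K'$ are $U(1)$-invariant, the cut can be chosen $U(1)$-invariant.*

*Proof.* **Splitting the Hilbert space.** The fixed-point algebra of $\theta$ and $\theta_N$ is $\mathcal B=\mathcal A_N^{\rm even}\otimes\mathcal A_S^{\rm even}$. Averaging over these two symmetries shows that $\mathcal B$ acts irreducibly on each nonzero joint eigenspace of $\Theta$ and $\Theta_N$.

By Lemma 3 and (T4), $\mathcal H$ is a subrepresentation of the GNS representation of $\psi_N\otimes\psi_S$. On $\mathcal B$, the latter is a tensor product of representations. An irreducible subrepresentation of a tensor product is itself equivalent to a tensor product. Indeed, its central support is a product of minimal central projections, and a tensor product of factors is of type I only if both factors are.

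So some joint eigenspace contains a vector whose state factorises on $\mathcal B$. This pure state of $\mathcal A$ is invariant under $\theta$ and $\theta_N$. It is therefore a product of pure even states of $\mathcal A_N$ and $\mathcal A_S$. Putting $N'=N\setminus M$ and $S'=S\setminus M$, we obtain
$$\mathcal H=\mathcal H_N\otimes\mathcal H_S=\mathcal H_{N'}\otimes\mathcal H_M\otimes\mathcal H_{S'},\tag{4}$$
with irreducible graded factors.

In the $U(1)$-invariant case, the rotations preserve the normal states $\psi_{N'}$ and $\psi_{S'}$. They are therefore implemented on the corresponding factors by charge operators $Q_{N'}$ and $Q_{S'}$ with integer spectrum.

**Purifying the two sides.** Expand $\Psi=\sum_j\xi_j\otimes f_j$ in a homogeneous orthonormal basis $(f_j)$ of $\mathcal H_{S'}$. In the $U(1)$-invariant case, use charge eigenvectors. Let $\psi_j$ be the state on $N'$ defined by $\xi_j/\|\xi_j\|$. Trace distance does not increase under measurement, so Lemma 3 gives
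$$\sum_j\|\xi_j\|^2\,\|\psi_j-\psi_{N'}\|\approx0.$$
Thus some homogeneous unit vector $\xi\in\mathcal H_{N'}\otimes\mathcal H_M$ approximately purifies $\psi_{N'}$. Similarly, some $\xi'\in\mathcal H_M\otimes\mathcal H_{S'}$ approximately purifies $\psi_{S'}$. In the $U(1)$-invariant case, both have definite charge.

Add half-filled ancillas. Identify the copy of $\mathcal H_M$ in $\xi$ with ancilla modes in $M\cap N$, and the copy in $\xi'$ with ancilla modes in $M\cap S$. Let $\Xi$ be $\xi\otimes\xi'$, tensored with an occupation-number vector for all other modes in $M$. Ancillas outside $M$ stay in their initial state. The state of $\Xi$ factorises between $N$ and $S$. By Lemma 3, it is negligibly close to $\psi$ outside $M$.

We choose the occupation numbers so that $\Xi$ has the same parity, or the same charge, as $\Psi$ with its ancillas. For the charge, note that the distributions of $Q_{N'}+Q_{S'}$ in $\Psi$ and in $\xi\otimes\xi'$ overlap. The total charges of these two vectors therefore differ by at most $2n|M|$, so a uniform number of ancillas suffices. Now (T4) provides the cut. ∎

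Fix Majorana operators $\gamma_N\in\mathcal A_{M\cap N}$ and $\gamma_S\in\mathcal A_{M\cap S}$, and put $J=i\gamma_N\gamma_S$. If $E$ is a cut, so is $JE$, with the same error.

**Lemma 6.** *Suppose the wire of $(K,K')$ is even. After adding ancillas, there is a continuous family $(E_t)_{t\in\mathbb R}$ of cuts for $(K,\rho_tK')$ such that*
$$E_{t+\pi}=J^\eta E_t\qquad\text{for some }\eta\in\{0,1\}.$$

*Proof.* First let $E$ and $E'$ be cuts of the same wire. By Lemma 2(a) and (4), both $E\Psi$ and $E'\Psi$ are negligibly close to products of homogeneous vectors in $\mathcal H_N\otimes\mathcal H_S$. Their states agree outside $M$. Applying (T4) on each half-plane gives
$$E'\Psi\approx W_NW_SE\Psi,$$
with homogeneous unitaries $W_N\in\mathcal A_{M\cap N}$ and $W_S\in\mathcal A_{M\cap S}$. They have equal parity, because $E$ and $E'$ are even.

The even unitary $Z=(W_NW_SE)^*E'$ satisfies $Z\Psi\approx\Psi$. Its principal powers satisfy $\|Z^s\Psi-\Psi\|\le\|Z\Psi-\Psi\|$ for $0\le s\le1$. So $W_NW_SEZ^s$ is a path of cuts. The even unitaries of a finite CAR algebra form a connected set, and so do the odd unitaries. Hence a path of cuts joins $E'$ to $E$ or to $JE$.

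Now subdivide $[0,\pi]$ so finely that the state $\mu_t$ on $M^+$ varies negligibly on each subinterval. A cut at one point of a subinterval is then a cut throughout it. By Lemmas 4(a) and 5, applied successively, every subdivision point has an even wire and a cut with the uniform error bound of Lemma 5. Use the same cut at $0$ and $\pi$, which is possible because $\rho_\pi K'=K'$.

Join consecutive cuts as above, and concatenate the paths after multiplying them by suitable powers of $J$. Each path involves only two of the chosen cuts, so errors do not accumulate. Extend to $\mathbb R$ by the stated relation. ∎

## 5. Protocols and control spins

Let $X$ be a finite set or a finite union of circles. Its elements are called *labels*. A *configuration* $x$ assigns a label $x_v$ to every vertex.

A *protocol* consists of even unitaries $U_v(x_v)$ and $E_e(x_v,x_w)$, continuous in the labels, with these properties:

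1. $U_v$ is supported in $F_v$. For $e=(v,w)$, the gate $E_e$ is supported in the part of $F_v\cup F_w$ lying in the two triangles at $e$.
2. For each configuration, the edge gates commute.
3. With $V(x)=\prod_eE_e\prod_vU_v$, the restriction of $\omega^{V(x)}$ to each triangle is negligibly close to a pure state.

By Lemma 2(b), face gates and continuous families of cuts form a protocol.

The density matrix on $\Delta$ depends only on the three labels of $\Delta$. Its top eigenspace is a homogeneous line $\mathcal L_\Delta(x)$, so it defines a line bundle over $X^3$.

If $x'$ and $x$ differ at finitely many vertices, cancelling the unchanged gates defines a local unitary
$$W(x',x)=V(x')V(x)^*.$$
It satisfies $W(x'',x)=W(x'',x')W(x',x)$, and:

**(W)** If $x'$ and $x$ differ only at $v$, then $W(x',x)$ is supported in the six triangles at $v$. It depends only on the labels at $v$ and its neighbours.

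Call a protocol *completed* if $V(x)$ is given a last layer of even gates $Y_\Delta\in\mathcal A_\Delta$, continuous in the labels of $\Delta$, such that $\omega^{V(x)}\approx\omega_0$ on every triangle. Here $\omega_0$ is a product state independent of $x$. Property (W) still holds.

For a completed protocol, let $x,x'$ differ at no more than seven vertices. Then $W(x',x)$ approximately preserves the pure state $\omega_0$ on its support, so $|\omega_0(W(x',x))|\approx1$. Let $a(x',x)$ be the phase of this expectation. Where defined,
$$a(x'',x)\approx a(x'',x')\,a(x',x).\tag{5}$$

Below, $\sigma$ runs over vertices, edges and triangles.

**Lemma 7.** *Consider a completed protocol and fix $o\in X$.*

*(a) There are continuous functions $\nu_\sigma:X^\sigma\to U(1)$, equal to $1$ whenever some argument equals $o$, such that*
$$a(x',x)\approx\prod_{\sigma\ni v}\frac{\nu_\sigma(x')}{\nu_\sigma(x)}\tag{6}$$
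*whenever $x',x$ differ only at $v$.*

*(b) Suppose that, for all such pairs and some continuous phase functions $u_v,d_\sigma$,*
$$a(x',x)\approx\frac{u_v(x'_v)}{u_v(x_v)}\prod_{\sigma\ni v}\frac{d_\sigma(x')}{d_\sigma(x)}.\tag{7}$$
*Give $X$ its uniform probability measure. Place a spin $L^2(X)$ at each vertex, in the constant vector $1$. Apply the gates of $V(x)$ as controlled gates, followed by the diagonal gates $\overline{d_\sigma}$. The result is negligibly close to $\omega_0$ at each site, and to the vector $u_v$ on each spin.*

*Proof.* (a) For a finite vertex set $I$, let $x^I$ equal $x$ on $I$ and $o$ elsewhere. Define
$$\nu_I(x)=\prod_{I'\subset I}a(x^{I'},x^\emptyset)^{(-1)^{|I\setminus I'|}}.$$
This equals $1$ if some argument is $o$. Let $I_v$ consist of $v$ and its six neighbours. Möbius inversion gives
$$a(x^{I_v},x^\emptyset)=\prod_{I\subset I_v}\nu_I(x).$$

Suppose $I$ contains non-adjacent vertices $u,w$. Group the factors of $\nu_I$ in fours, according to whether $I'$ contains $u$ and $w$. By (5), each group compares the phase for changing $u$ at two values of the label at $w$. By (W), these phases are equal. So $\nu_I\approx1$.

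The remaining nonempty sets $I$ are simplices. Finally, (W) gives $a(x',x)=a(x'^{I_v},x^{I_v})$, and (5) yields (6).

(b) On the fermions, the resulting state is the average of the states $\omega^{V(x)}$. The expectation of $|u_v\rangle\langle u_v|$ is the average, over $x$ and $x'_v$, of
$$\frac{u_v(x_v)}{u_v(x'_v)}\prod_{\sigma\ni v}\frac{d_\sigma(x)}{d_\sigma(x')}\;\omega^{V(x)}\big(W(x',x)\big).$$
The last factor is $\approx a(x',x)$, so this expression is $\approx1$. ∎

## 6. Restoring charge conservation

**Proposition 8.** *After adding ancillas, every $\omega\in\mathcal P$ has a $U(1)$-invariant disentangler.*

*Proof.* We may assume $\omega$ is SRE, with disentangler $K$. Call a protocol with angular labels *covariant* if shifting all angles by $t$ applies $\rho_t$ to every gate.

Orient every edge. By Lemmas 4(b) and 6, each edge $e=(v,w)$ has a family of cuts $E_t$ for $(K,\rho_tK)$, with exponent $\eta_e$. Put
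$$U_v(\phi_v)=U_v(\rho_{\phi_v}K),\qquad E_e(\phi_v,\phi_w)=\rho_{\phi_v}(E_{\phi_w-\phi_v}).$$
This is a covariant protocol with labels in $\mathbb R/2\pi\mathbb Z$.

For fixed $L$, we arrange that only finitely many families $E_t$ occur up to translation. This is possible because the curves $t\mapsto\mu_t$ are uniformly Lipschitz in a fixed finite-dimensional space. They therefore have a finite net of negligible mesh. The family chosen for a member of the net serves for all nearby curves.

**Step 1: reducing the period to $\pi$.** By continuity, the parity of $\mathcal L_\Delta$ does not depend on the angles. Shifting $\phi_v$ by $\pi$ multiplies each edge gate at $v$ by a rotated $J^{\eta_e}$. This changes the parity of $\mathcal L_\Delta$ by $\eta_e+\eta_{e'}$, where $e,e'$ are the sides of $\Delta$ at $v$. Hence all the $\eta_e$ are equal.

If they are $0$, the protocol is already $\pi$-periodic. Suppose they are $1$.

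For each corner $(v,\Delta)$, reserve a fresh empty ancilla mode at a site of $\Delta$ near $v$. Denote its two Majorana operators by $\gamma_{v,\Delta,e}$, where $e$ runs over the sides of $\Delta$ at $v$. At each vertex, consider the six commuting operators
$$i\gamma_{v,\Delta,e}\gamma_{v,\Delta',e},\qquad e=\Delta\cap\Delta'\ni v.$$
Include in the face gate an even unitary that takes the vacuum of these six modes to an even joint eigenvector. At label $\phi_v$, rotate this unitary by $\rho_{\phi_v}$.

For $e=(v,w)$, with adjacent triangles $\Delta\subset N$ and $\Delta'\subset S$, put
$$b=\rho_{\phi_v}(\gamma_{v,\Delta',e}),\qquad c=\rho_{\phi_w}(\gamma_{w,\Delta,e}),\qquad \Sigma_e=(1+bc)/\sqrt2.$$
The gate $\Sigma_e$ exchanges $b$ and $c$ up to sign. It turns the two Majorana pairs crossing $e$ into one pair inside $\Delta$ and one inside $\Delta'$. The gates $\Sigma_e$ commute, since they use distinct Majorana operators. After all of them are applied, the new modes are in a pure state on each triangle.

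Take $\phi_v=0$ and $\phi_w=t\in[0,\pi]$, and write $c=c_t$. Define
$$\widetilde E_t=e^{t\gamma_Nc_t/2}\,e^{t\gamma_Sb/2}\;\frac{1+bc_t}{\sqrt2}\;E_t.\tag{8}$$
Each of the first two factors is an even unitary inside one triangle, so they preserve property 3. Gates of different edges still commute.

At $t=\pi$ we have $c_\pi=-c_0$, $E_\pi=JE_0$ and $1-bc_0=c_0b(1+bc_0)$. Therefore
$$\widetilde E_\pi=(\gamma_Nc_\pi)(\gamma_Sb)(c_0b)J\,\widetilde E_0.$$
Every Majorana operator occurs twice in the prefactor, so the prefactor is a scalar. Multiply (8) by a continuous phase to make it $\pi$-periodic, and extend it covariantly.

In both cases we now have a covariant protocol with $X=\mathbb R/\pi\mathbb Z$.

**Step 2: the line bundles are trivial.** Consider any covariant protocol whose labels consist of an angle and possibly a sign $s_v$. Fix the signs, and list the vertices of $\Delta$ counterclockwise as $u,v,w$.

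By covariance, $\mathcal L_\Delta$ is isomorphic to a pullback from the torus of differences $(\phi_v-\phi_u,\phi_w-\phi_u)$. It therefore has the same Chern number $c_\Delta(s)$ on the three oriented coordinate tori $(\phi_u,\phi_v)$, $(\phi_v,\phi_w)$ and $(\phi_w,\phi_u)$.

Now let $x$ differ from a fixed configuration $x^0$ only in the angles at the ends of an edge $e$. Let $\mathcal L(x)$ be the tensor product of the lines of all triangles touching $e$. Apply $W(x,x^0)$ to a unit vector of $\mathcal L(x^0)$ and project onto $\mathcal L(x)$. This gives a continuous section of norm $\approx1$, so $\mathcal L$ has Chern number zero.

Only the two triangles $\Delta,\Delta'$ containing $e$ depend on both angles, and they orient $e$ oppositely. Hence $c_\Delta(s)=c_{\Delta'}(s)$. So $c_\Delta(s)$ is independent of $\Delta$. Since it depends only on the signs at the vertices of $\Delta$, it is also independent of $s$.

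Let $c$ be this integer for the protocol of Step 1. To show $c=0$, we build an auxiliary covariant protocol for two copies of the state, with labels in $\{\pm\}\times\mathbb R/2\pi\mathbb Z$.

- For faces with sign $+$ and edges with signs $(+,+)$, use two copies of the gates of Step 1.
- For faces with sign $-$ and edges with signs $(-,-)$, use the $\tau$-images of those gates at the negated angles.
- For mixed edges, the wire is a stack of two copies. Lemmas 4(c) and 6 give $2\pi$-periodic cuts, after adding ancillas. If the Majorana modes of Step 1 are present, also apply $\Sigma_e$ in each copy, using the $\tau$-images of the Majorana operators at the vertex with sign $-$.

Property 3 follows from Lemma 2(b), as in Step 1.

When all signs are $+$, the Chern number is $8c$: there are two copies, and the torus is a fourfold cover. Time-reversal invariance of $\omega$ gives
$$\mathcal L_\Delta(-,\phi)=T\,\mathcal L_\Delta(+,-\phi),$$
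where $T$ is an antiunitary implementing $\tau$ on $\Delta$. The map $\phi\mapsto-\phi$ preserves the orientation of a two-torus, while $T$ reverses Chern numbers. So the Chern number is $-8c$ when all signs are $-$. Independence of the signs forces $c=0$.

**Step 3: completing the protocol.** Return to the protocol of Step 1. Since $c=0$, the bundle $\mathcal L_\Delta$ has a continuous unit section on the torus $\phi_u=0$. This section takes values in the unit sphere of one parity sector. That sphere is 2-connected, so the section is null-homotopic.

By homotopy lifting, there is a continuous even unitary $Y_\Delta$ taking the section to a fixed occupation-number vector. Extend $Y_\Delta$ covariantly. This completes the protocol, with a $U(1)$-invariant product state $\omega_0$.

The triangle density matrices form an equicontinuous family. By the finite-net argument above, we can use only finitely many functions $Y_\Delta$ up to translation.

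**Step 4: removing the phases.** Apply Lemma 7(a) with $o=0$. For an edge or a triangle, $\nu_\sigma$ equals $1$ on the coordinate circles. Hence $\nu_\sigma=e^{if_\sigma}$ with $f_\sigma$ real and continuous. For a vertex,
$$\nu_v=u_ve^{if_v},\qquad u_v(\phi)=e^{2im_v\phi},\qquad m_v\in\mathbb Z.$$

For $x',x$ differing only at $v$, put $F(x',x)=\sum_{\sigma\ni v}\big(f_\sigma(x')-f_\sigma(x)\big)$. Covariance gives $a(x'+t,x+t)=a(x',x)$. By (6),
$$F(x'+t,x+t)-F(x',x)$$
is therefore negligibly close to $2\pi\mathbb Z$. It is continuous in $t$ and vanishes at $t=0$, so it is negligible. Averaging over $t$ proves (7) with the shift-invariant functions
$$d_\sigma(x)=\exp\Big(\frac i\pi\int_0^\pi f_\sigma(x+t)\,dt\Big).$$

Let $U(1)$ act on $L^2(\mathbb R/\pi\mathbb Z)$ by translation, so that $e^{-2ik\phi}$ has charge $2k$. All gates in Lemma 7(b) are then $U(1)$-invariant, and they form a circuit at scale $L$.

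**Step 5: replacing the spins by finitely many fermion modes.** Keep $L$ fixed. Our gates are equicontinuous functions of the angles, and hence so are the $\nu_\sigma$. It follows that the $m_v$ are bounded and that the $d_\sigma$ are equicontinuous. By Arzelà–Ascoli, we may assume at negligible cost that the whole circuit uses finitely many gates up to translation.

Write each gate as $e^{iH}$, with $H$ bounded, self-adjoint and $U(1)$-invariant. Replace it by $\exp(i\Pi_\ell H\Pi_\ell)$, where $\Pi_\ell$ restricts each of its spins to $|k|\le\ell$. These gates are $U(1)$-invariant and converge strongly as $\ell\to\infty$.

The output at a site or spin depends on boundedly many gates. They act on a finite-dimensional fermion space and on spins initially in the vector $1$. The local outputs therefore converge uniformly in position. Choose $\ell\ge\sup_v|m_v|$ so large that the error is negligible.

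Represent each truncated spin on $2\ell$ ancilla Kramers pairs at a site near $v$. The vector of charge $2k$ corresponds to filling the first $\ell+k$ pairs. Extend the gates by the identity outside this subspace. The initial vector $k=0$ is a symmetric ancilla state, and each $u_v$ has definite charge. Proposition 1 with $G=U(1)$ finishes the proof. ∎

## 7. Restoring time reversal

By Proposition 8, we may assume that $\omega$ has a $U(1)$-invariant disentangler $K$. Take labels $s_v=\pm1$, with disentanglers $K$ and $\tau K$.

Call a protocol *symmetric* if its gates are $U(1)$-invariant and reversing all signs applies $\tau$ to each gate. Symmetric protocols exist for all large $L$. Indeed, for each oriented edge $(v,w)$, Lemmas 4(d) and 5 give $U(1)$-invariant cuts when $s_v=+1$. Use their $\tau$-images for the opposite signs.

### The remaining obstruction

In a symmetric protocol, $\mathcal L_\Delta(s)$ has a definite integer charge $Q_\Delta(s)$, and $Q_\Delta(-s)=Q_\Delta(s)$. As an even function of three signs, it has a unique expansion
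$$Q_\Delta(s)=Q^0_\Delta+\sum_{e=\{v,w\}\subset\Delta}k_{\Delta,e}\,\frac{1-s_vs_w}{2}.\tag{9}$$
Flipping one sign shows that the sum of any two coefficients $k_{\Delta,e}$ is an integer. So the three coefficients lie all in $\mathbb Z$ or all in $\frac12+\mathbb Z$.

By (W) and charge conservation, $\sum_{\Delta\ni v}Q_\Delta(s)$ does not depend on $s_v$. The coefficient of $s_vs_w$ in this sum therefore vanishes, which gives
$$k_{\Delta,e}+k_{\Delta',e}=0\qquad\text{for }e=\Delta\cap\Delta'.\tag{10}$$
Hence all the coefficients in the plane have one common value $\kappa\in\{0,\frac12\}$ modulo $1$. This value is additive under stacking of protocols.

**Proposition 9.** *If $\omega$ has symmetric protocols with $\kappa=0$ for an unbounded set of $L$, then $\omega$ is trivial.*

*Proof.* **Making the charges constant and even.** At each edge, place fresh half-filled ancilla reservoirs in $M\cap N$ and $M\cap S$. Multiply the edge gate by a $U(1)$-invariant unitary that moves a prescribed integer charge between the reservoirs and leaves them in an occupation-number vector. Choose this unitary for $s_v=+1$, and use its $\tau$-image for the opposite signs. The result is again a symmetric protocol.

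Since $\kappa=0$, equation (10) lets us cancel the sum in (9) by such transfers. For fixed $L$ the transfers are uniformly bounded, so reservoirs of a fixed size suffice. Thus we may assume that $Q_\Delta$ is independent of $s$.

Further transfers, independent of $s$ and of size at most one, make every $Q_\Delta$ even. This is possible because every $\mathbb Z_2$-valued 2-cochain on the plane is a coboundary.

**Completing the protocol.** On each site, $\tau$ is implemented by a charge-preserving antiunitary $T$ with $T^2=(-1)^Q$. The sign is forced by the one-dimensional vacuum sector. In particular, the number of modes is even, and every even-charge sector contains a $T$-invariant vector. So each triangle has a symmetric product state of charge $Q_\Delta$.

Choose a $U(1)$-invariant unitary $Y_\Delta(s)$ taking $\mathcal L_\Delta(s)$ to that state, with $Y_\Delta(-s)=\tau(Y_\Delta(s))$. This completes the protocol with a symmetric $\omega_0$. Consequently
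$$a(-s',-s)=\overline{a(s',s)}.\tag{11}$$

**Removing the phases.** Expand logarithms of the functions $\nu_\sigma$ in the monomials $s_\sigma=\prod_{v\in\sigma}s_v$, and regroup. Formula (6) then holds with $\nu_\sigma$ replaced by $e^{i\lambda_\sigma s_\sigma}$, for some real numbers $\lambda_\sigma$.

Call a phase function $d$ *admissible* if $d(-s)=\overline{d(s)}$. The vertex and triangle factors are admissible, so they cancel from (11). What remains is
$$\exp\Big(4i\sum_{w\text{ adjacent to }v}\lambda_{vw}s_vs_w\Big)\approx1\qquad\text{for all }v\text{ and }s.$$
Flipping one $s_w$ gives $e^{8i\lambda_{vw}}\approx1$. At negligible cost we may therefore take $\lambda_e=\pi j_e/4$ with $j_e\in\mathbb Z$. The same relation then shows that $\sum_{e\ni v}j_e$ is even for every $v$.

Since the plane is simply connected, there is a set $\mathcal T$ of triangles whose boundary modulo two consists of the edges with odd $j_e$. Up to constant phases, the edge factors can now be regrouped into integer powers of the functions $s_vs_w$, together with the functions
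$$\exp\Big(\frac{i\pi}4(1+s_us_v+s_vs_w+s_ws_u)\Big),\qquad \{u,v,w\}\in\mathcal T.$$
All these functions are even and take values $\pm1$, so they are admissible. This proves (7) with $u_v=1$ and admissible $d_\sigma$.

**Realising the spins.** With $|1\rangle,|2\rangle$ as in Section 3, put $|\pm\rangle=(|1\rangle\pm i|2\rangle)/\sqrt2$. These vectors have equal charge and are exchanged by time reversal. Their uniform superposition is the symmetric ancilla state $|1\rangle$.

Use them as the control spins in Lemma 7(b), and extend the gates by the identity outside their span. Every gate is then invariant under $U(1)$ and $\tau$. Proposition 1, with the full symmetry group, shows that $\omega$ is trivial. ∎

### Proof of Theorem A

Equivalent states have equal index by [1]. We prove the converse.

For each state in $\mathcal P$, apply Proposition 8 and fix a symmetric protocol for every large $L$. Denote its obstruction by $\kappa_L$. The state $\omega_{\rm KM}$ is not trivial, so Proposition 9 forces $\kappa_L(\omega_{\rm KM})=\frac12$ for all large $L$.

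Let $\operatorname{Ind}(\omega)=+1$. Suppose that $\kappa_L(\omega)=\frac12$ for an unbounded set of $L$. The stacked protocols for $\omega\otimes\omega_{\rm KM}$ then have $\kappa=0$, so that state is trivial. This is impossible, since its index is $-1$. Hence $\kappa_L(\omega)=0$ for all large $L$, and $\omega$ is trivial by Proposition 9.

Finally, let $\operatorname{Ind}(\omega)=\operatorname{Ind}(\omega')$. Both $\omega\otimes\omega'$ and $\omega'\otimes\omega'$ have index $+1$, so both are trivial. Therefore
$$\omega\sim\omega\otimes\omega'\otimes\omega'\sim\omega'.\qquad∎$$

## 8. Proof of Theorem B

We use the uniform Roe algebra $\mathcal U=\ell^\infty(\mathbb Z^2)\rtimes\mathbb Z^2$, which Kubota [13] applied to disordered phases. It is the norm closure of the bounded finite-range operators on $\ell^2(\mathbb Z^2)$. An exponentially local projection $P$ is a matrix over $\mathcal U$.

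For an automorphism $\alpha$ of a $C^*$-algebra $\mathcal B$, the Pimsner–Voiculescu theorem [14] gives a natural exact sequence
$$K_j(\mathcal B)\to K_j(\mathcal B\rtimes_\alpha\mathbb Z)\to\ker\big(1-\alpha_*\text{ on }K_{j-1}(\mathcal B)\big)\to0.$$
The group $K_0(\ell^\infty)$ consists of the bounded integer-valued functions, and $K_1(\ell^\infty)=0$.

Apply the sequence to the first translation. It shows that $K_0(\ell^\infty)\to K_0(\ell^\infty\rtimes\mathbb Z)$ is onto. It also identifies $K_1(\ell^\infty\rtimes\mathbb Z)$ with the bounded integer-valued functions invariant under that translation. Applying the sequence to the second translation gives an exact sequence
$$K_0(\ell^\infty)\to K_0(\mathcal U)\to\mathbb Z\to0.$$
By naturality, the rank-zero Bott class $b$ of $C^*(\mathbb Z^2)=C(\mathbb T^2)\subset\mathcal U$ maps to a generator of $\mathbb Z$. So $[P]=d+kb$, with $k\in\mathbb Z$ and $d$ in the image of $K_0(\ell^\infty)$.

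Entrywise complex conjugation fixes $d$. It sends $b$ to $-b$, because it reverses Chern numbers. Time-reversal invariance makes $\bar P$ conjugate to $P$ by an on-site unitary. Hence $k=0$, and $[P]$ is a difference of classes of on-site projections.

Consequently, for suitable $j,j'$, the projection $P'=P\oplus1_{2j}\oplus0_{2j'}$ is homotopic, through projections over $\mathcal U$, to an on-site projection $D$. Passing from $\omega_P$ to $\omega_{P'}$ adds filled and empty Kramers pairs, which are symmetric ancillas.

The homotopy gives $D=VP'V^*$, where $V=e^{iH_1}\cdots e^{iH_m}$ and the $H_i$ are self-adjoint matrices over $\mathcal U$. Approximate the $H_i$ by self-adjoint finite-range operators. This gives a unitary $V'$ for which $P''=V'P'V'^*$ is exponentially local and $\|P''-D\|<\frac14$.

The operators $(1-t)P''+tD$ have no spectrum in $[\frac14,\frac34]$. Let $P_t$ be their spectral projections above $\frac12$. By the Riesz formula and the Combes–Thomas estimate [15, Theorem 10.5], $P_t$ and $\dot P_t$ are exponentially local, uniformly in $t$. So is the Kato generator $i[\dot P_t,P_t]$, whose flow carries $P''$ to $D$.

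Thus finitely many flows with exponentially local one-particle generators carry $P'$ to $D$. The second quantisation of such a generator is an interaction, and its LGA transports the corresponding quasi-free states [1, Appendix B]. Since $\omega_D$ is a product state, $\omega_{P'}$ is SRE. Hence $\omega_P\in\mathcal P$, and the formula for its index follows from [1]. ∎
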